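\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dett}{\det\nolimits'}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\sgn}{sgn}

\title[Hamilton cycles in Dirac hypergraphs]{An asymptotic formula for the number of Hamilton cycles in Dirac hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a $k$-uniform hypergraph on $n$ vertices with minimum codegree at least $\delta n$, where $\delta>1/2$. We determine the number $\Psi(G)$ of tight Hamilton cycles of $G$ up to a factor $1+O(1/n)$. The formula involves the entropy $\eta(G)$ of a canonical random walk in $G$ and the determinant of its covariance matrix. In particular, $\log\Psi(G)=n\eta(G)-n-\frac12\log n+O(1)$. It follows that the entropy lower bound of Joos and Xie can be exponentially far from the truth for every $k\ge3$, which answers their question, and that the least possible value of $\Psi(G)$ is $\Theta(\delta^n(n-1)!)$. The formula extends to Hamilton $\ell$-cycles and perfect matchings, for every $\delta$ above the threshold for their existence.
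\end{abstract}

\maketitle

\section{Introduction}

By Dirac's theorem~\cite{Dirac}, minimum degree $n/2$ forces a Hamilton cycle in a graph on $n\ge3$ vertices. Cuckler and Kahn~\cite{CK1,CK2} found the number $\Psi(G)$ of these cycles on the exponential scale. Their answer uses a parameter that makes sense for any $k$-uniform hypergraph ($k$-graph) $G$. A \emph{perfect fractional matching} gives weights $\mathbf x_e\ge0$ to the edges so that each vertex has total weight $1$, and $h(G)$ is the maximum of $\sum_e\mathbf x_e\log(1/\mathbf x_e)$ over these weightings. All our logarithms are natural.

\begin{theorem}[\cite{CK1,CK2}]
Every $n$-vertex graph $G$ of minimum degree at least $n/2$ satisfies $\log\Psi(G)=2h(G)-n+o(n)$.
\end{theorem}

Now let $0\le\ell<k$, put $d=k-\ell$, and assume $d\mid n$. A \emph{Hamilton $\ell$-cycle} of a $k$-graph $G$ is a subgraph formed by the edges $\{v_{id+1},\dots,v_{id+k}\}$, $0\le i<n/d$, for some cyclic ordering $v_1,\dots,v_n$ of $V(G)$. We denote their number by $\Psi_\ell(G)$. Thus $\Phi=\Psi_0$ counts perfect matchings and $\Psi=\Psi_{k-1}$ counts \emph{tight} Hamilton cycles. Let $\delta_j(G)$ be the least number of edges containing a set of $j$ vertices.

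R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS} proved that $\delta_{k-1}(G)\ge\delta n$ with $\delta>1/2$ forces a tight Hamilton cycle for large $n$. Glock, Gould, Joos, K\"uhn and Osthus~\cite{GGJKO} showed that there are $e^{-O(n)}n!$ of them. Estimates with a subexponential error were obtained by Ferber, Hardiman and Mond~\cite{FHM}, who gave a lower bound in terms of $\delta$ for $\ell\le k-2$, and by Kwan, Safavi and Wang~\cite{KSW}, who proved $\log\Phi(G)=h(G)-(1-1/k)n+o(n)$. For tight cycles, the best previous result is due to Joos and Xie.

\begin{theorem}[\cite{JX}]\label{thm:JX}
Let $k\ge2$ and $\delta>1/2$. Every $n$-vertex $k$-graph $G$ with $\delta_{k-1}(G)\ge\delta n$ satisfies
\begin{equation}\label{eq:JX}
\log\Psi(G)\ge kh(G)-n\log\binom n{k-1}+n\log n-n-o(n),
\end{equation}
and hence $\Psi(G)\ge(\delta-o(1))^nn!$.
\end{theorem}

They asked whether \eqref{eq:JX} is tight for all such $G$. We show that it is not, and we find the correct count up to a factor $1+O(1/n)$.

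Let $X=(X_1,\dots,X_k)$ be a random ordered edge of $G$. We call $X$ \emph{stationary} if its first $\ell$ entries and its last $\ell$ entries have the same joint distribution. We call it \emph{balanced} if every vertex appears among the last $d$ entries with probability $d/n$. With $H$ denoting Shannon entropy, define
\[
\eta_\ell(G)=\max\{H(X_{\ell+1},\dots,X_k\mid X_1,\dots,X_\ell): X\text{ is stationary and balanced}\}.
\]
Under our hypotheses the maximising distribution is unique. It defines a stationary random walk, which at each step appends $d$ vertices according to their conditional distribution given the last $\ell$ vertices. If $c_v^{(i)}$ is the number of times that $v$ is appended in step $i$, then the \emph{covariance matrix} $\Sigma=\Sigma_\ell(G)$ is given by
\begin{equation}\label{eq:Sigmadef}
\Sigma(u,v)=\frac nd\sum_{i\in\mathbb Z}\operatorname{Cov}\big(c_u^{(0)},c_v^{(i)}\big)\qquad(u,v\in V(G)).
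\end{equation}
It is symmetric and annihilates the all-ones vector $\one$. We write $\dett\Sigma$ for its determinant on $\one^\perp$, and we omit the index $\ell$ when $\ell=k-1$.

\begin{theorem}\label{thm:tight}
Let $k\ge2$, $\delta>1/2$, and let $n$ be sufficiently large. Every $n$-vertex $k$-graph $G$ with $\delta_{k-1}(G)\ge\delta n$ satisfies
\[
\Psi(G)=\big(1+O(1/n)\big)\,\frac{(n-1)!}{2n^n}\cdot\frac{e^{n\eta(G)}}{\sqrt{\dett\Sigma(G)}},
\]
and $\dett\Sigma(G)=\Theta(1)$. In particular, $\log\Psi(G)=n\eta(G)-n-\frac12\log n+O(1)$.
\end{theorem}

The implied constants depend only on $k$ and $\delta$, and the order of the error term is best possible. The theorem sharpens both parts of Theorem~\ref{thm:JX}.

\begin{theorem}\label{thm:cor}
Let $k\ge2$, $1/2<\delta<1$, and let $n$ be sufficiently large. For $n$-vertex $k$-graphs $G$ with $\delta_{k-1}(G)\ge\delta n$, the following hold.
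\begin{enumerate}[label=\normalfont(\roman*)]
\item Inequality \eqref{eq:JX} is true with $\frac12\log n+O(1)$ in place of $o(n)$.
\item If $k\ge3$, there is $c>0$ such that, for infinitely many $n$, some $G$ exceeds the bound \eqref{eq:JX} by at least $cn$.
\item If $0\le\ell<k$ and $d\mid n$, the minimum of $\Psi_\ell(G)$ is $\Theta(\delta^{n/d}\Psi_\ell(K_n^{(k)}))$. In particular, the minimum of $\Psi(G)$ is $\Theta(\delta^n(n-1)!)$.
\end{enumerate}
\end{theorem}

Our most general result allows any $\ell$ and other degree conditions. A $k$-graph on $n\equiv\ell\pmod d$ vertices is \emph{Hamilton $\ell$-connected} if any two disjoint ordered $\ell$-sets are the ends of a Hamilton $\ell$-path. For $\ell=0$ this means that it has a perfect matching. In the spirit of Kelly, M\"uyesser and Pokrovskiy~\cite{KMP}, let $\mu_j(k,\ell)$ be the infimum of those $\delta$ for which $\delta_j(G)\ge\delta\binom n{k-j}$ implies Hamilton $\ell$-connectedness for all large $n\equiv\ell\pmod d$.

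\begin{theorem}\label{thm:general}
Let $0\le\ell<k$, $1\le j<k$ and $\delta>\mu_j(k,\ell)$. Let $n$ be sufficiently large and divisible by $d=k-\ell$. Every $n$-vertex $k$-graph $G$ with $\delta_j(G)\ge\delta\binom n{k-j}$ satisfies
\[
\Psi_\ell(G)=\big(1+O(1/n)\big)\,\frac{\Psi_\ell(K_n^{(k)})}{n^n}\cdot\frac{e^{n\eta_\ell(G)/d}}{\sqrt{\dett\Sigma_\ell(G)}},
\]
and $\dett\Sigma_\ell(G)=\Theta(1)$.
\end{theorem}

By definition, $\mu_j(k,0)$ is the threshold for perfect matchings, and the theorem reduces the error $o(n)$ in~\cite{KSW} to $O(1)$. For $\ell\ge1$, Montgomery and Pavez-Sign\'e~\cite[Lemma~2.6]{MPS} showed that $\mu_{k-1}(k,\ell)$ is the codegree threshold for Hamilton $\ell$-cycles. This is $1/2$ if $d\mid k$ and $1/(d\lceil k/d\rceil)$ otherwise~\cite{RRS,KMO}. So the theorem covers every codegree density above the threshold.

Determinantal formulae of this kind are known for matrices. McCullagh~\cite{McC} found one for the permanent, and Divoux and Wang~\cite{DW} used it to count Hamilton cycles in tournaments. Yi~\cite{Yi} has related approximations for perfect matchings in dense graphs. These works are close to the case $k=2$ of our results, but our proof is different.

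Section~\ref{sec:overview} sketches the argument. In Section~\ref{sec:prelim} we state a general theorem on Markov chains, and in Section~\ref{sec:walk} we show that it applies to the walk above. Section~\ref{sec:prob} contains the probabilistic estimates. Section~\ref{sec:count} proves the general theorem and deduces the results stated here.

\section{Proof overview}\label{sec:overview}

The walk of maximum entropy has the same probability of tracing out each Hamilton cycle. We therefore need the probability, essentially, that it visits each vertex exactly once in $n/d$ steps. This is a coefficient $Z$ of the trace of a power of a transfer matrix $\bP$, which has one variable $z_v$ for each vertex.

We interpolate linearly between the walk and a sequence of independent uniform vertices, and compute the derivative of $\log Z$. This derivative is a value of a linear functional $\Lambda$ on polynomials. The functional satisfies two exact identities: multiplication by $\bP$ leaves it unchanged, and every vertex occurs exactly once. Together they express first-order deviations of $\Lambda$ from evaluation at $z=\one$ in terms of second-order ones. Absorbers in the sense of~\cite{RRS} show that the second-order deviations are a small fraction of the first-order ones, at the price of a bounded increase in the degree.

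This contraction can be repeated linearly many times. It therefore turns the weak assumption $Z\ge e^{-\gamma n}n!/n^n$ into a formula for the derivative with error $O(1/n)$. The formula in turn shows that the assumption never fails along the interpolation. The combination of exact identities, stability and continuity is familiar from the use of loop equations in random matrix theory.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout, $V$ has size $n$, where $n$ is large and divisible by $d$, and $N=n/d$. We write $\ex_v$ and $\ex_x$ for uniform averages over $v\in V$ and $x\in V^d$. For a vector $f$ indexed by $V$, let $\bar f=\ex_vf_v$. For a tuple or multiset $U$, let $f(U)=\sum_{v\in U}f_v$ and $z^U=\prod_{v\in U}z_v$, with multiplicities. The letters $c,C$ denote positive constants that may change from line to line.

We use polynomials in $z=(z_v)_{v\in V}$ whose coefficients are real square matrices, and we identify scalars with multiples of $I$. The coefficient of $z^U$ in $M$ is $[z^U]M$. The norm of a constant matrix is its largest absolute row sum, and $\|M\|=\sum_U\|[z^U]M\|$. The \emph{mass} of a row of $M$ is the sum of the absolute values of all coefficients in that row. Inequalities between polynomials are meant for each entry of each coefficient.

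\subsection{Dirac hypergraphs}
An \emph{$\ell$-walk with $i$ steps} is a sequence $v_1,\dots,v_{id+\ell}$ in which $\{v_{i'd+1},\dots,v_{i'd+k}\}$ is an edge for $0\le i'<i$. It leads from its first $\ell$ entries to its last $\ell$ entries, and the other entries are \emph{inner}. It is a Hamilton $\ell$-path if it lists every vertex once.

\begin{lemma}[{\cite[Lemma~3.7]{GGJKO}}]\label{lem:conn}
Let $\delta>1/2$, let $n$ be sufficiently large, and let $G$ be an $n$-vertex $k$-graph with $\delta_{k-1}(G)\ge\delta n$. Then any two disjoint ordered $(k-1)$-sets are the ends of a tight Hamilton path.
\end{lemma}

A tight path on $id+\ell$ vertices is also an $\ell$-path. Hence $\mu_{k-1}(k,\ell)\le1/2$ for all $\ell$.

Call a sequence of vertices \emph{good} if its entries are distinct and induce a Hamilton $\ell$-connected subgraph. The next lemma is a standard inheritance statement; compare~\cite{KMP}.

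\begin{lemma}\label{lem:sample}
In the setting of Theorem~\ref{thm:general}, there is a constant $m\ge2k$, divisible by $d$, with the following property. Consider a sequence of length $q\in\{m+\ell,m+k\}$ in which at most $2k$ entries are prescribed and distinct, and the others are independent and uniform. Then it is good with probability at least $1-1/(100m)$.
\end{lemma}

\begin{proof}
Fix $\delta'$ with $\mu_j(k,\ell)<\delta'<\delta$. A repetition has probability at most $q^2/n$. Choose $j$ positions and condition on distinct values there. Count the $(k-j)$-sets of other random positions that complete these values to an edge. This count has mean at least $(\delta-o(1))\binom{q-3k}{k-j}$, and each entry affects it by at most $q^{k-j-1}$. By the bounded differences inequality, it is below $\delta'\binom q{k-j}$ with probability at most $e^{-cq}$. A union bound over the $j$ positions finishes the proof, if $m$ is large.
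\end{proof}

\subsection{Labelled chains}
Let $\cS$ be a finite set, and let $P_x$, for $x\in V^d$, be non-negative $\cS\times\cS$ matrices such that $P=\ex_xP_x$ is stochastic. They define a Markov chain that moves from $S$ to $S'$ and \emph{emits} the label $x$ with probability $n^{-d}P_x(S,S')$. Let $\sigma$ be a stationary distribution, written as a row vector, and put
\[
\Pi=\one\sigma,\qquad \bP=\ex_xz^xP_x,\qquad Z=[z^V]\tr\bP^N .
\]
We speak of a \emph{$(d,b)$-chain} if $|\cS|\le n^b$ and the following hold for some integer $1\le a\le b$.
\begin{enumerate}[label=(P\arabic*)]
\item We have $\|P_x\|\le b$ for all $x$. For any $a$ labels $y_1,\dots,y_a$, there is a row vector $\kappa$ with sum at most $b$ that dominates every row of $P_{y_1}\cdots P_{y_a}$.
\item We have $\|P^i-\Pi\|\le b(1-1/b)^i$ for all $i\ge0$.
\item The stationary chain emits each vertex $d/n$ times per step on average.
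\item For each $x$ with distinct entries there is a polynomial $B_x$ with $0\le B_x\le b\bP^a$ and $\sigma B_x(\one)\one=1$. Setting $B_x=0$ for all other $x$, we have $\ex_xz^xB_x\le b\bP^{a+1}$.
\end{enumerate}
Define $\Sigma$ by \eqref{eq:Sigmadef}, where $c_v^{(i)}$ now counts emissions.

\begin{theorem}\label{thm:chain}
Fix $d$ and $b$. For large $n$ divisible by $d$, every $(d,b)$-chain satisfies $\dett\Sigma=\Theta(1)$ and
\[
Z=\big(1+O(1/n)\big)\frac{n!}{n^n}(\dett\Sigma)^{-1/2}.
\]
\end{theorem}

\section{The walk of maximum entropy}\label{sec:walk}

In this section $G$ is as in Theorem~\ref{thm:general}, $V=V(G)$, $m$ is given by Lemma~\ref{lem:sample}, and $a=m/d$. Let $\cS$ be the set of $\ell$-tuples of distinct vertices. We show that the walk from the introduction is a $(d,b)$-chain with $b=O(1)$.

\begin{lemma}\label{lem:walks}
Let $S,S'\in\cS$, $u\in V$ and $Y\subseteq V$ with $|V\setminus Y|\le n/(100m)$. There are at least $cn^{3m-\ell-1}$ $\ell$-walks with $3a$ steps from $S$ to $S'$ in which one inner entry is $u$ and all others lie in $Y$.
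\end{lemma}

\begin{proof}
Take a sequence of length $3m+\ell$ that starts with $S$, ends with $S'$, has $u$ in position $m+\ell+1$, and is otherwise random. With probability at least $1/2$, all random entries lie in $Y$ and the three intervals $[im+1,(i+1)m+\ell]$, $i=0,1,2$, are good. Reordering the inner entries of each interval then gives a walk. Each walk arises from $O(1)$ sequences.
\end{proof}

Let $A_x(S,S')=1$ if the concatenation $Sx$ is an ordered edge ending with $S'$, and $A_x(S,S')=0$ otherwise. For $\theta\in\mathbb R^V$, the matrix $A_\theta=\ex_xe^{\theta(x)}A_x$ is primitive by Lemma~\ref{lem:walks}. Let $\rho(\theta)$ be its Perron eigenvalue and $r>0$ a right eigenvector. The \emph{chain of $\theta$} is given by
\begin{equation}\label{eq:Px}
P_x(S,S')=\frac{e^{\theta(x)}A_x(S,S')\,r(S')}{\rho(\theta)\,r(S)}.
\end{equation}
Let $Sx$ be any stationary random ordered edge, ending with $S'$. Since $\ex\log r(S)=\ex\log r(S')$, Gibbs' inequality gives
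\begin{equation}\label{eq:gibbs}
H(x\mid S)\le d\log n+\log\rho(\theta)-\ex\,\theta(x).
\end{equation}
Equality holds exactly when $x$ has the conditional distribution prescribed by the chain. By irreducibility, this means that $Sx$ is a step of the stationary chain.

\begin{lemma}\label{lem:theta}
There is $\theta$ with $\rho(\theta)=1$, $\bar\theta\ge0$ and $\ex_v|\theta_v|=O(1)$ whose chain satisfies {\normalfont(P3)}. A step of this stationary chain is the unique maximiser in the definition of $\eta_\ell(G)$, and $\eta_\ell(G)=d\log n-d\bar\theta$.
\end{lemma}

\begin{proof}
The function $f(\theta)=\log\rho(\theta)-d\bar\theta$ is unchanged by adding a constant to $\theta$, and $f(0)\le0$. We claim that
\begin{equation}\label{eq:coercive}
f(\theta)\ge c\,\ex_v|\theta_v-\bar\theta|-C.
\end{equation}
Assume $\bar\theta=0$. Let $v_1,\dots,v_{2m}$ be independent and uniform, and let $\mathcal G$ be the event that they are distinct and span a Hamilton $\ell$-cycle. Apply Lemma~\ref{lem:sample} to the cyclic intervals $[1,m+\ell]$ and $[m+1,2m+\ell]$. This shows that $\mathcal G$ fails with probability at most $1/(40m)$, even given any one $v_i$. Hence
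\[
\ex\Big[(2+\sgn\theta_{v_1})1_{\mathcal G}\sum_i\theta_{v_i}\Big]\ge\Big(1-\frac{6m}{40m}\Big)\ex_v|\theta_v|.
\]
Reweight the sample proportionally to $(2+\sgn\theta_{v_1})1_{\mathcal G}$, choose an ordered Hamilton $\ell$-cycle on it, and let $Sx$ be a uniformly random one of its $2a$ ordered edges. Then $Sx$ is stationary and $\ex\,\theta(x)\ge c\,\ex_v|\theta_v|$. It takes each value with probability $O(n^{-k})$, so $H(x\mid S)\ge d\log n-C$. Now \eqref{eq:gibbs} gives \eqref{eq:coercive}.

Thus $f$ has a minimiser $\theta$, which we normalise by $\rho(\theta)=1$. Then $-C\le f(\theta)=-d\bar\theta\le0$, and \eqref{eq:coercive} gives $\ex_v|\theta_v|=O(1)$. By the formula for the derivative of a simple eigenvalue, $\partial\log\rho/\partial\theta_v$ is the mean number of emissions of $v$ per step. This gives (P3). For every balanced random edge, the right side of \eqref{eq:gibbs} equals $d\log n-d\bar\theta$, which proves the rest.
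\end{proof}

\begin{lemma}\label{lem:ischain}
The chain in Lemma~\ref{lem:theta} is a $(d,b)$-chain with $b=O(1)$, and
\[
\Psi_\ell(G)=\Psi_\ell(K_n^{(k)})\,e^{N\eta_\ell(G)}Z/n!.
\]
\end{lemma}

\begin{proof}
We first show that $\theta$ is bounded. Write $A_\theta^{3a}(S,S')=W(S,S')e^{\theta(S')}$. Here $W(S,S')$ is the sum of $n^{-3m}e^{\theta(U)}$ over the walks with $3a$ steps from $S$ to $S'$, where $U$ lists the inner entries. Put $T=\ex_ve^{\theta_v}\ge1$. Lemma~\ref{lem:walks} applies to $Y=\{v:\theta_v\ge-C\}$ for large $C$. So the walks with $u$ as an inner entry contribute at least $ce^{\theta_u}n^{-\ell-1}$ to $W(S,S')$. Summing over $u$, we obtain
\[
cTn^{-\ell}\le W(S,S')\le T^{3m-\ell}n^{-\ell}.
\]
Every row sum of $A_\theta^{3a}$ is therefore at least $cT$. As $\rho(\theta)=1$, we get $T=O(1)$ and $W=\Theta(n^{-\ell})$. The rows of $A_\theta^{3a}$ are thus comparable, and so are the entries of $r$.

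From any state, the expected number of emissions of $u$ in $3a$ steps is now $\Theta(e^{\theta_u}/n)$: the lower bound comes from the walks just counted, and the upper bound from $T=O(1)$. By (P3), this forces $\theta_u=O(1)$.

Consequently $P_x=\Theta(A_x)$ entrywise, and all entries of $P^{3a}$ and $\sigma$ are $\Theta(n^{-\ell})$. This implies (P2). It also implies (P1), since a product of $a$ matrices $P_y$ has at most one non-zero column.

For (P4), let $x$ have distinct entries. An \emph{absorber} for $x$ is a triple $(S,U,S')$, with $S,S'\in\cS$ and $U$ a set of $m-\ell$ vertices, such that $SUS'$ and $SUxS'$ are both good. By Lemma~\ref{lem:sample}, a positive proportion of all triples are absorbers. Let $B_x(S,S')=c_xn^{-m}\sum_Uz^Uz^{S'}$, summed over absorbers, with $c_x$ chosen so that $\sigma B_x(\one)\one=1$. Then $c_x=\Theta(1)$. Each absorber yields a path from $S$ to $S'$ with inner vertex set $U$, and another with inner vertex set $U\cup x$. These paths have probabilities $\Theta(n^{-m})$ and $\Theta(n^{-m-d})$, which gives both inequalities in (P4).

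Finally, let $\Psi^*$ count the orderings of $V$ that define a Hamilton $\ell$-cycle of $G$. By symmetry, $\Psi^*/n!=\Psi_\ell(G)/\Psi_\ell(K_n^{(k)})$. The factors $r$ in \eqref{eq:Px} cancel around a cycle, so $Z=n^{-n}e^{n\bar\theta}\Psi^*=e^{-N\eta_\ell(G)}\Psi^*$.
\end{proof}

\section{Probabilistic properties of labelled chains}\label{sec:prob}

We now consider an arbitrary $(d,b)$-chain. Implied constants depend only on $d$ and $b$. Let $R=\sum_{i\ge0}(P^i-\Pi)$. Then
\[
\|R\|=O(1),\qquad R(I-P)=(I-P)R=I-\Pi,\qquad R\Pi=\Pi R=0.
\]
Let $p_x=\sigma P_x\one$, and let $c_u(x)$ be the number of occurrences of $u$ in $x$. By (P3),
\begin{equation}\label{eq:Sigma}
\Sigma(u,v)+\frac dn=N\ex_xc_u(x)c_v(x)p_x+N\ex_{x,y}c_u(x)c_v(y)\,\sigma(P_xRP_y+P_yRP_x)\one.
\end{equation}

\subsection{The covariance matrix}

\begin{lemma}\label{lem:cov}
The matrix $\Sigma$ is invertible on $\one^\perp$, and $\dett\Sigma=\Theta(1)$. If $\Sigma^+$ denotes its pseudo-inverse, then $\Sigma-I$ and $\Sigma^+-I$ have entries $O(1/n)$.
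\end{lemma}

\begin{proof}
The claim on $\Sigma-I$ follows from \eqref{eq:Sigma}, (P1) and (P3). Let $f\perp\one$ and $g=R\,\ex_xf(x)P_x\one$. For states $S,S'$ and a multiset $U$, put $\Delta(S,U,S')=f(U)+g(S')-g(S)$. Along the stationary chain, the values of $\Delta$ on single steps are martingale differences. Hence, if the chain moves from $S$ to $S'$ in $i$ steps and emits $U$, then $\ex\Delta(S,U,S')^2=i\,f^{\mathsf T}\Sigma f/N$.

Now choose a uniformly random $x$ with distinct entries, and then $(S,U,S')$ with probability $\sigma(S)[z^U]B_x(S,S')$. By (P4), the laws of $(S,U,S')$ and $(S,U+x,S')$ are at most $2b$ times the laws for $a$ and $a+1$ steps of the chain. Since $f(x)=\Delta(S,U+x,S')-\Delta(S,U,S')$, we get
\[
c|f|^2/n\le\ex f(x)^2\le Cf^{\mathsf T}\Sigma f/N.
\]
So $I+K=\Sigma+\one\one^{\mathsf T}/n$ has all eigenvalues at least $c$, and $K$ has entries $O(1/n)$. The identity $(I+K)^{-1}=I-K+K(I+K)^{-1}K$ gives the claim on $\Sigma^+$. Also $\log\det(I+K)=\tr K+O(\tr K^2)=O(1)$.
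\end{proof}

\subsection{An upper bound}
The next proof uses the random ordering idea of Radhakrishnan~\cite{Rad}, applied to blocks as in Luria's bound for hypergraph matchings~\cite{Luria}.

\begin{lemma}\label{lem:upper}
If $U\subseteq V$ has size $\alpha n$, then $\|[z^{V\setminus U}]\bP^i\|\le\exp(-n+C\alpha^2n+o(n))$ for all $i$, uniformly in $U$.
\end{lemma}

\begin{proof}
Put $W=V\setminus U$. We must bound the probability that the chain, from a given state, emits precisely $W$, with no repetition. This is at most $1$, so we may assume that $\alpha$ is below a small constant. Let $L=\lceil\log^2n\rceil$. After conditioning on fewer than $L$ initial steps, which changes $\alpha$ by $o(1)$, we may assume that $|W|=dLT$ for an integer $T$.

Let $P'$ be $\bP$ evaluated at the indicator vector of $W$, and let $D'=P'-P$. Then $\|D'\|=O(\alpha)$ and $\sigma D'\one=-d\alpha+O(\alpha^2)$, by (P1) and (P3). The vector $g=\one+RD'\one$ has entries $1+O(\alpha)$, and
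\begin{equation}\label{eq:tau}
P'g=g+\Pi D'\one+D'RD'\one\le\tau g,\qquad\text{where }\tau=1-d\alpha+O(\alpha^2).
\end{equation}

A \emph{block} is a sequence $Q$ of $L$ labels. Its weight $\omega(Q)$ is the probability of emitting $Q$, summed over all initial states. For $Y\subseteq W$, let $\omega[Y]$ be the total weight of the blocks inside $Y$. Our probability is at most $\sum\prod_i\omega(Q_i)$, summed over sequences $Q_1,\dots,Q_T$ of blocks of positive weight that together list $W$ exactly once.

Put $Y_i=Q_i\cup\dots\cup Q_T$. Choosing blocks one at a time from the unused vertices, proportionally to their weights, shows that $\sum\prod_i\omega(Q_i)/\omega[Y_i]\le1$. Group the sequences according to the unordered family $\{Q_1,\dots,Q_T\}$. For a uniformly random order of a family, Jensen's inequality gives $\ex\prod_i\omega[Y_i]^{-1}\ge\prod_i(\ex\,\omega[Y_i])^{-1}$. So our probability is at most the maximum of $\prod_i\ex\,\omega[Y_i]$ over all families.

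Fix a family and put $p=(T-i+1)/T$. A block inside $W$ that meets $q$ members of the family lies in $Y_i$ with probability at most $p^q$. Reveal such a block label by label. Given the past, the next label fails to meet $d$ new members with probability $O(L^2/n)$, by (P1). Applying \eqref{eq:tau} at each step, we obtain
\[
\ex\,\omega[Y_i]\le2|\cS|\big(\tau p^d+O(L^2/n)\big)^L\le2|\cS|\,\tau^L(p+o(1))^{dL}.
\]
As $(2|\cS|)^T=e^{o(n)}$ and $\int_0^1\log p\,dp=-1$, the product over $i$ is at most $\exp(-(1+\alpha)|W|+O(\alpha^2n)+o(n))$. Since $|W|=(1-\alpha)n$, the lemma follows.
\end{proof}

\subsection{Absorbing a random label}

\begin{lemma}\label{lem:absorb}
Let $L\ge2a$ be fixed and $n$ large. For any $g\colon V^d\to[-1,1]$, every row of $\ex_xg(x)(z^x\bP^L-\bP^{L+1})$ has mass $O(L^{-1/2})$. The implied constant does not depend on $L$.
\end{lemma}

\begin{proof}
Write $M\approx M'$ if all rows of $M-M'$ have mass $O(L^{-1/2})$. Put $L'=L-a+1$ and
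\[
\operatorname{Av}(B)=\frac1{L'}\sum_{i=0}^{L'-1}\bP^iB\bP^{L'-1-i}.
\]
Suppose that $-b\bP^q\le B\le b\bP^q$ with $q\in\{a,a+1\}$, and let $\beta=\sigma B(\one)\one$. We claim that $\operatorname{Av}(B)\approx\beta\bP^{L-a+q}$.

Run the chain from $S$, with states $S_0,S_1,\dots$. Let $\psi_i$ be the ratio of the coefficients of $z^U$ in $B(S_i,S_{i+q})$ and $\bP^q(S_i,S_{i+q})$, where $U$ is emitted in steps $i+1,\dots,i+q$. Row $S$ of the difference has mass at most $\ex|\frac1{L'}\sum_i\psi_i-\beta|$. We have $|\psi_i|\le b$. By (P2), the conditional mean of $\psi_i$ given the first $i'\le i$ steps is $\beta+O((1-1/b)^{i-i'})$. So the second moment of this deviation is $O(1/L)$, proving the claim.

Labels with repeated entries contribute mass $O(1/n)$, so we may assume that $g$ vanishes on them. Apply the claim to each $B_x$, and then to $\ex_xg(x)z^xB_x$. This gives
\[
\ex_xg(x)z^x\bP^L\approx\ex_xg(x)z^x\operatorname{Av}(B_x)=\operatorname{Av}\big(\ex_xg(x)z^xB_x\big)\approx\ex_xg(x)\,\bP^{L+1}.\qedhere
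\]
\end{proof}

\section{Counting Hamilton cycles}\label{sec:count}

Until Section~\ref{sec:interp}, we work with a $(d,b)$-chain that satisfies
\begin{equation}\label{eq:weak}
Z\ge e^{-\gamma n}n!/n^n.
\end{equation}
The small constant $\gamma\in(0,1)$ is chosen in Lemma~\ref{lem:stable}. The constants before that lemma do not depend on it.

\subsection{Two identities}
Define the linear functional
\[
\Lambda(M)=Z^{-1}\sum_{i\ge0}[z^V]\tr(M\bP^i).
\]
Then $\Lambda(I)=1$, and $\Lambda$ vanishes on monomials whose degree is not a multiple of $d$. If $\deg M<n$, then $\Lambda(M\bP)=\Lambda(\bP M)=\Lambda(M)$.

For polynomials of bounded degree, write $M\equiv M'$ if $M-M'=Y(\bP-I)+(\bP-I)Y'$ with $Y,Y'$ of bounded degree. In that case $\Lambda(\phi M)=\Lambda(\phi M')$ for every scalar polynomial $\phi$ of degree at most $2n/3$. Put $D=\bP-P$. Taking $Y=MR$ or $Y'=RM$ gives
\begin{equation}\label{eq:oneside}
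M\equiv M\Pi+MRD\qquad\text{and}\qquad M\equiv\Pi M+DRM,
\end{equation}
and hence
\begin{equation}\label{eq:reduce}
M\equiv\Pi M\Pi+DRM\Pi+MRD.
\end{equation}

For the second identity, let $\partial_u=\partial/\partial z_u$, $\cD_u=z_u\partial_u$, $\bar\cD=\ex_u\cD_u$ and $\bP_u=N\cD_u\bP$. Every scalar polynomial $\phi$ satisfies
\begin{equation}\label{eq:loop}
\Lambda\big(\phi(\bP_u-I)\big)=\Lambda\big((\bar\cD\phi)\bP_u-\cD_u\phi\big).
\end{equation}
Indeed, we may assume that $\phi$ is homogeneous of degree $id\le n$, so that $\bar\cD\phi=(i/N)\phi$. Applying $\cD_u$ to $\phi\tr\bP^{N-i}$ does not change the coefficient of $z^V$. The product rule then gives $\Lambda(\phi)=\Lambda(\cD_u\phi)+(1-i/N)\Lambda(\phi\bP_u)$.

\subsection{Diffuse polynomials}
For real $s\ge0$, let $\cC_0(s)$ be the set of polynomials $M$ with
\[
\|\partial_{v_1}\cdots\partial_{v_i}M\|\le(s/n)^i\qquad\text{for all }i\ge0\text{ and }v_1,\dots,v_i\in V.
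\]
In particular, $\cC_0(0)$ consists of the constant matrices of norm at most $1$. Put
\[
\zeta_v=z_v-\bar z,\qquad w=\bar z^d-1.
\]
For $j\ge1$, let $\cC_j(s)$ consist of all $wM_0+\ex_v\zeta_vM_v$ with $M_0,M_v\in\cC_{j-1}(s)$. Unfolding this definition expresses each element through \emph{components} in $\cC_0(s)$. The sets $\cC_j(s)$ are convex, symmetric and increasing in $s$. For bounded $i$ and $j$, the product rule and induction on $j$ give the following facts, where $\cC_{-1}(s)=\{0\}$.
\begin{enumerate}[label=(F\arabic*)]
\item $\cC_i(s)\cC_j(s')\subseteq\cC_{i+j}(s+s')$. Moreover, if $M\in\cC_0(s)$ and $E_U\in\|[z^U]M\|\,\cC_0(s')$ for each $U$, then $\sum_Uz^UE_U\in\cC_0(s+s')$.
\item If all $M_v\in\cC_j(s)$, then $\ex_vz_vM_v\in\cC_j(s+1)$. Hence $\cC_{j+1}(s)\subseteq4\,\cC_j(s+d)$.
\item $\partial_v\cC_j(s)\subseteq\frac sn\cC_j(s)+O(1/n)\,\cC_{j-1}(s+d)$.
\end{enumerate}
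Our aim is to bound
\[
\lambda_j(s)=\sup\{|\Lambda(M)|:M\in\cC_j(s)\}.
\]

We write $\cO_i$ for any sum of $O(1)$ terms $\bar z^pF$, where $p=O(1)$, $F\in O(1)\,\cC_{i'}(0)$ and $i\le i'=O(1)$. Thus $\cO_i\cO_{i'}=\cO_{i+i'}$ and $\cO_i\in O(1)\,\cC_i(O(1))$. Expanding $z^x=\prod_i(\bar z+\zeta_{x_i})$ gives
\begin{equation}\label{eq:expand}
z^x=1+w+\bar z^{d-1}\zeta(x)+\bar z^{d-2}\sum_{i<i'}\zeta_{x_i}\zeta_{x_{i'}}+\cdots.
\end{equation}
In particular, $D=wP+\bar z^{d-1}D_1+\cO_2=\cO_1$, where $D_1=\ex_x\zeta(x)P_x$.

\begin{lemma}\label{lem:apriori}
For $s\le cn$, we have $\lambda_0(s)\le\exp(2\gamma n+Cs^2/n)$. If $X\in\cC_j(s)$ with $j\le3$, then deleting all terms of degree above $n/2$ from its components leaves it in $\cC_j(s)$ and changes $\Lambda(X)$ by at most $e^{-n}$.
\end{lemma}

\begin{proof}
For a constant matrix $A$, Lemma~\ref{lem:upper} and \eqref{eq:weak} give
\[
|\Lambda(z^UA)|\le\|A\|\exp(\gamma n+o(n)+C|U|^2/n),
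\]
and $\Lambda(z^UA)=0$ unless $U$ is a set. If $M\in\cC_0(s)$, then summing the defining bounds over $v_1,\dots,v_i$ shows that its part of degree at least $i$ has norm at most $\min(1,s^i/i!)$. For $e^{C+1}s\le i\le n$, we have $(s^i/i!)e^{Ci^2/n}\le1$. Summing over the degrees proves the first claim. The change in the second claim is at most $e^{O(n)}(2es/n)^{n/2}\le e^{-n}$.
\end{proof}

\begin{lemma}\label{lem:smooth}
For every $\eps\in(0,1)$ there is a constant $s_0$ such that, for $i\in\{1,2\}$, each $\cO_i$ is congruent to an element of $O(\eps)\,\cC_{i-1}(s_0+O(1))$. The implied constants do not depend on $\eps$.
\end{lemma}

\begin{proof}
First consider $F=\ex_x(z^x-1)M_x$, with constant matrices $M_x$ of norm at most $1$. For any fixed $L$,
\[
F\equiv\bP^aY,\qquad\text{where }Y=\ex_xM_x\bP^a(z^x\bP^L-\bP^{L+1}).
\]
Expand the factor $\bP^a$ in $Y$ as an average over $y_1,\dots,y_a$, and let $\kappa$ be as in (P1). For fixed $S$ and $S'$, the entry $(M_xP_{y_1}\cdots P_{y_a})(S,S')$ equals $\kappa(S')g(x)$ with $|g|\le1$. So Lemma~\ref{lem:absorb} shows that every row of $Y$ has mass $O(L^{-1/2})$. Using (P1) for the left factor $\bP^a$, we get $\|\bP^aY\|=O(L^{-1/2})\le\eps$ for large $L$.

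By (F1) and (F2), also $\bP^aY\in C_L\,\cC_0(C_L)$ for some constant $C_L\ge1$. The two bounds together give $\bP^aY\in\eps\,\cC_0(s_0)$ with $s_0=C_L^2/\eps$.

Both $wM_0$ and $\ex_v(z_v\bar z^{d-1}-1)M_v$ have the form of $F$, and
\[
\zeta_v=\bar z(z_v\bar z^{d-1}-1)-z_vw.
\]
By (F2), every element of $\cC_1(0)$ is therefore congruent to one of $3\eps\,\cC_0(s_0+1)$. Apply this to the innermost level of an element of $\cC_{i'}(0)$, and use (F1) and (F2).
\end{proof}

\begin{lemma}\label{lem:linear}
Uniformly in $u\in V$,
\[
\bP_u-I\equiv\big(w+\bar z^{d-1}(\Sigma\zeta)_u\big)\Pi+\cO_2+\zeta_u\cO_1.
\]
\end{lemma}

\begin{proof}
The polynomial $\bP_u=N\ex_xc_u(x)z^xP_x$ is an average of $z^xP_x$ in which one entry of $x$ is $u$ and the others are independent and uniform. Put $P_u=N\ex_xc_u(x)P_x$ and $P_u'=N\ex_xc_u(x)\zeta(x)P_x=\zeta_uP_u+\cO_1$. By \eqref{eq:expand},
\[
\bP_u=P_u+wP_u+\bar z^{d-1}P_u'+\cO_2+\zeta_u\cO_1.
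\]
Applying \eqref{eq:reduce} twice, any bounded constant matrix $A$ satisfies $A\equiv\Pi(A+DRA+ARD)\Pi+\cO_2$. We use this for $A=P_u$ and $A=I$, and we apply \eqref{eq:reduce} once to $wP_u$ and $P_u'$. Since $\sigma P_u\one=1$, $\sigma PR=0$ and $RP\one=0$, we obtain
\[
\bP_u-I\equiv\big(w+\bar z^{d-1}\sigma(P_u'+D_1RP_u+P_uRD_1)\one\big)\Pi+\cO_2+\zeta_u\cO_1.
\]
By \eqref{eq:Sigma} and $\sum_v\zeta_v=0$, the factor multiplying $\bar z^{d-1}$ is $(\Sigma\zeta)_u$.
\end{proof}

\subsection{Stability}
The next lemma is the contraction described in Section~\ref{sec:overview}.

\begin{lemma}\label{lem:contract}
There is a constant $s_1\ge1$ such that, for $j\in\{1,2,3\}$ and $s\le cn$,
\[
\lambda_j(s)\le\frac14\lambda_j(s+s_1)+\frac Cn\big((s+1)\lambda_{j-1}(s+s_1)+\lambda_{j-2}(s+s_1)\big)+e^{-n}.
\]
\end{lemma}

\begin{proof}
Let $\eps$ be small, take $s_0$ from Lemma~\ref{lem:smooth}, and let $s_1=s_0+C$ for a large $C$. Call a polynomial \emph{small} if its value under $\Lambda$ is $O(\eps)\lambda_j(s+s_1)$. Let $X=wM_0+\ex_u\zeta_uM_u\in\cC_j(s)$. By Lemma~\ref{lem:apriori}, at a cost of $e^{-n}$ we may assume that its components have degree at most $n/2$. We can then use congruences freely.

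By \eqref{eq:reduce} and Lemma~\ref{lem:smooth}, any constant matrix $A$ satisfies $A\equiv\Pi A\Pi+E$ with $E\in O(\eps)\|A\|\,\cC_0(s_0+O(1))$. Apply this to each coefficient of each component of $X$. By (F1), it follows that $X-\Pi X\Pi$ is small.

Put $\psi_0=\sigma M_0\one$, $\psi_u=\sigma M_u\one$ and $\phi_u=\psi_0+\bar z\sum_v\Sigma^+(u,v)\psi_v$. Lemma~\ref{lem:cov} gives $\phi_u\in O(1)\,\cC_{j-1}(s+1)$. Since $\Sigma\one=\Sigma^+\one=0$ and $\Sigma^+\Sigma\zeta=\zeta$,
\[
\ex_u\phi_u\big(w+\bar z^{d-1}(\Sigma\zeta)_u\big)\Pi=\Pi X\Pi+(\ex_u\zeta_u\psi_u)\,w\Pi.
\]
The last term is small, by Lemma~\ref{lem:smooth} applied to $w\Pi$. So is $\ex_u\phi_u(\cO_2+\zeta_u\cO_1)$, by the same lemma applied for each $u$. Lemma~\ref{lem:linear} now shows that $X-\ex_u\phi_u(\bP_u-I)$ is small.

By \eqref{eq:loop}, we may replace $\ex_u\phi_u(\bP_u-I)$ by
\[
\ex_xz^xP_x\,\frac1d\sum_{i=1}^d\bar\cD\phi_{x_i}-\ex_uz_u\partial_u\phi_u.
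\]
By (F2) and (F3), this lies in $O(\frac{s+1}n)\,\cC_{j-1}(s+s_1)+O(\frac1n)\,\cC_{j-2}(s+s_1)$. It remains to choose $\eps$ so that the small terms total at most $\frac14\lambda_j(s+s_1)$.
\end{proof}

\begin{lemma}\label{lem:thin}
We have $\lambda_0(s)\le1+C\lambda_1(C)+C\int_0^s\lambda_1(s'+d)\,ds'$.
\end{lemma}

\begin{proof}
Introduce a further variable $y$. Reduce a polynomial $Y(z,y)$ modulo $y^d-1$ to the form $\sum_{i<d}y^iY^{(i)}(z)$, and put $\red Y=\sum_{i<d}\bar z^iY^{(i)}$. Then
\[
\red\big((z_v-y)Y\big)=\zeta_v\red Y+wY^{(d-1)}.
\]
For $M\in\cC_0(s)$ and $\tau\in[0,1]$, let $M_\tau=M(\tau z+(1-\tau)y\one)$. This substitution does not increase norms, and each derivative in $z$ produces a factor $\tau$. So $M_\tau^{(i)}\in\cC_0(\tau s)$, and likewise $(\partial_vM)_\tau^{(i)}\in\frac sn\cC_0(\tau s)$. Therefore
\[
\frac{d}{d\tau}\red M_\tau=\sum_v\red\big((z_v-y)(\partial_vM)_\tau\big)\in O(s)\,\cC_1(\tau s+d).
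\]
We have $\red M_1=M$. Also $\Lambda(\red M_0)=\Lambda(A)$ for the constant matrix $A=M_0^{(0)}$, which has norm at most $1$. By \eqref{eq:reduce}, applied to $A$ and to $I$, we have $A\equiv(\sigma A\one)I+\cO_1$. So $|\Lambda(A)|\le1+C\lambda_1(C)$, and integrating over $\tau$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:stable}
There is $\gamma=\gamma(d,b)>0$ such that \eqref{eq:weak} implies $\lambda_1(s)=O(1/n)$ and $\lambda_3(s)=O(1/n^2)$ for every fixed $s$.
\end{lemma}

\begin{proof}
Put $\tilde\lambda_j(s)=2^{-s/s_1}\lambda_j(s)$. Choose $\beta>0$ small in terms of $d$, $b$ and $s_1$, and then $\gamma$ small in terms of $\beta$. By Lemma~\ref{lem:apriori} and (F2),
\begin{equation}\label{eq:boundary}
\tilde\lambda_j(s)\le n^{-2}\qquad\text{for }j\le3\text{ and }\beta n\le s\le2\beta n.
\end{equation}
For $s\le\beta n$ and $1\le j\le3$, Lemma~\ref{lem:contract} becomes
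\begin{equation}\label{eq:rec}
\tilde\lambda_j(s)\le\frac12\tilde\lambda_j(s+s_1)+\frac{2C}n\big((s+1)\tilde\lambda_{j-1}(s+s_1)+\tilde\lambda_{j-2}(s+s_1)\big)+e^{-n}.
\end{equation}
Let $m_j$ be the supremum of $\tilde\lambda_j$ on $[0,2\beta n]$, which is finite. From \eqref{eq:boundary} and \eqref{eq:rec}, we get $m_1\le\frac12m_1+O(\beta)m_0+n^{-2}$. From \eqref{eq:boundary} and Lemma~\ref{lem:thin}, we get $m_0\le1+O(m_1)$. These implied constants do not depend on $\beta$, so $m_0=O(1)$.

Now iterate \eqref{eq:rec} until \eqref{eq:boundary} applies. For $j=1,2,3$ in turn, this gives
\[
\tilde\lambda_1(s)=O\Big(\frac{s+1}n\Big),\qquad\tilde\lambda_2(s)=O\Big(\frac{(s+1)^2}n\Big),\qquad\tilde\lambda_3(s)=O\Big(\frac{(s+1)^3}{n^2}\Big)
\]
throughout $[0,2\beta n]$.
\end{proof}

\subsection{Interpolation}\label{sec:interp}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
For $t\in[0,1]$, replace each $P_x$ by $tP_x+(1-t)\Pi$. The result is a $(d,b')$-chain with the same $\sigma$, where $b'$ does not depend on $t$. Indeed, (P3) is preserved, and $P^i-\Pi$ is multiplied by $t^i$. For (P1), note that the rows of a product $A\Pi A'$ of non-negative matrices are dominated by $\|A\|\sigma A'$. For (P4), keep $B_x$ if $t\ge1/2$, and take $B_x=\bar z^{ad}\Pi$ otherwise.

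All notation now refers to the chain at time $t$, and a dot denotes $d/dt$. Let $\gamma=\gamma(d,b')$. We claim that whenever \eqref{eq:weak} holds,
\begin{equation}\label{eq:deriv}
\frac d{dt}\log Z=-\frac12\frac d{dt}\log\dett\Sigma+O(1/n).
\end{equation}

The left side equals $N\Lambda(\dot\bP)=N\Lambda(\dot P+\dot D)$. We have $\Pi\dot P=\dot P\Pi=0$ and $\dot R=R\dot PR$. So \eqref{eq:oneside} and \eqref{eq:reduce} give
\begin{align*}
\dot P&\equiv\dot PRD\equiv D\dot RD\equiv\Pi D\dot RD\Pi+\cO_3,\\
\dot D&\equiv\Pi(\dot D+DR\dot D+\dot DRD)\Pi+\cO_3.
\end{align*}
Thus $\dot\bP\equiv\dot q\,\Pi+\cO_3$, where $q=\sigma(D+DRD)\one$.

We expand $q$ using \eqref{eq:expand}. By (P3), $\ex_xp_x\zeta(x)=0$ and $\ex_xp_x\sum_i\zeta_{x_i}^2=\frac1N\sum_v\zeta_v^2$. Also $\sigma DRD\one=\bar z^{2d-2}\sigma D_1RD_1\one+\cO_3$. Multiplying a quadratic term by $\bar z^d=1+w$ changes it by $\cO_3$. Hence \eqref{eq:Sigma} gives
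\[
q=w+\frac{\bar z^{2d-2}}{2N}\big(\zeta^{\mathsf T}\Sigma\zeta-\zeta^{\mathsf T}\zeta\big)+\cO_3.
\]
The coefficients in the remainder have bounded derivatives in $t$, so its derivative is again $\cO_3$. Put $F=\bar z^{2d-2}(\zeta^{\mathsf T}\dot\Sigma\zeta)\Pi$. Lemma~\ref{lem:stable} yields
\[
\frac d{dt}\log Z=\frac12\Lambda(F)+O(1/n).
\]

By \eqref{eq:Sigma} and (P3), $\dot\Sigma$ has entries $O(1/n)$. So does $\Gamma=\Sigma^+\dot\Sigma$, and its row and column sums vanish. We apply \eqref{eq:loop} to $\phi_u=\bar z^{d-1}(\Gamma\zeta)_u=\cO_1$ and average over $u$. Since $\ex_u\phi_u=0$ and $\Sigma\Gamma=\dot\Sigma$, Lemmas~\ref{lem:linear} and~\ref{lem:stable} show that the left side is $\Lambda(F)/n+O(n^{-2})$.

On the right side, $\bar\cD\phi_u=\frac dn\phi_u$ and
\[
\cD_u\phi_u=\Gamma(u,u)\big(1+w+\bar z^{d-1}\zeta_u\big)+\frac{d-1}n\,z_u\bar z^{d-2}(\Gamma\zeta)_u.
\]
Thus $\ex_u[(\bar\cD\phi_u)\bP_u-\cD_u\phi_u]$ differs from $-\frac1n\tr\Gamma$ by an element of $O(1/n)\,\cC_1(O(1))$. By Lemma~\ref{lem:stable}, we conclude that $\Lambda(F)=-\tr\Gamma+O(1/n)$. As $\tr\Gamma=\frac d{dt}\log\dett\Sigma$, this proves \eqref{eq:deriv}.

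At $t=0$, the labels are independent and uniform, so $Z=n!/n^n$ and $\dett\Sigma=1$. Let $t_0\le1$ be maximal such that \eqref{eq:weak} holds on $[0,t_0]$. Integrating \eqref{eq:deriv} gives the asserted formula at $t_0$. Since $\dett\Sigma=\Theta(1)$ by Lemma~\ref{lem:cov}, inequality \eqref{eq:weak} is strict at $t_0$. By continuity, $t_0=1$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:general} and~\ref{thm:tight}]
Theorem~\ref{thm:general} follows from Lemmas~\ref{lem:theta} and~\ref{lem:ischain} and Theorem~\ref{thm:chain}. Theorem~\ref{thm:tight} is the case $j=\ell=k-1$, since $\mu_{k-1}(k,k-1)\le1/2$ and $\Psi(K_n^{(k)})=(n-1)!/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cor}]
Let $\mathbf x$ be a perfect fractional matching attaining $h(G)$. Choose an edge $e$ with probability $k\mathbf x_e/n$, and order it uniformly at random. The resulting $X$ is stationary and balanced, so
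\begin{equation}\label{eq:compare}
\eta_\ell(G)\ge\frac knh(G)+\log\big((k-1)!\,n\big)-H(X_1,\dots,X_\ell).
\end{equation}
For $\ell=k-1$, the last entropy is at most $\log\big((k-1)!\binom n{k-1}\big)$. With Theorem~\ref{thm:tight}, this gives (i).

For (ii), fix $q\ge3$ with $1-1/q>\delta$, and split the vertices into $q$ equal parts. Let $G$ consist of all $k$-sets that do not lie inside one part. Then $\delta_{k-1}(G)\ge\delta n$. As $G$ is regular, $\mathbf x$ is constant. A uniform $(k-1)$-tuple lies inside one part with probability $p+o(1)$, where $p=q^{2-k}<1$. For $(X_1,\dots,X_{k-1})$, this probability tends to $p(q-1)/(q-p)<p$. By Pinsker's inequality, $H(X_1,\dots,X_{k-1})$ falls short of its upper bound by a positive constant. Now \eqref{eq:compare} and Theorem~\ref{thm:tight} give (ii).

For (iii), we use that $\delta_{k-1}(G)\ge\delta n$ with $\delta>1/2$ implies $\frac knh(G)\ge\log\binom n{k-1}+\log\delta$. This is \cite[Theorem~6.1]{KSW}, in the form stated in \cite[Theorem~3.2]{JX}. Then \eqref{eq:compare} gives $\eta_\ell(G)\ge\log(\delta n^d)-O(1/n)$, and Theorem~\ref{thm:general} gives the lower bound.

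Conversely, fix $A\subseteq\mathbb Z_n$ of size $\lceil\delta n\rceil+k-1$, and let $G$ consist of the $k$-subsets of $\mathbb Z_n$ whose sum lies in $A$. All codegrees lie between $\delta n$ and $\delta n+k$. So $\eta_\ell(G)\le\log(n^{d-1}(\delta n+k))$, and Theorem~\ref{thm:general} gives the matching upper bound.
\end{proof}

\section{Conclusion}

The formula is explicit in several cases. If $k=2$ or $\ell=0$, uniqueness shows that the maximiser is invariant under reordering the edge, so it comes from a perfect fractional matching. For $\ell=0$, this gives $\log\Phi(G)=h(G)-(1-1/k)n+O(1)$. For graphs, view the optimal $\mathbf x$ as a symmetric doubly stochastic matrix with eigenvalues $1=\xi_1>\xi_2\ge\dots\ge\xi_n$. Then $\Sigma=(I+\mathbf x)(I-\mathbf x)^{-1}$ on $\one^\perp$, and
\[
\Psi(G)=\big(1+O(1/n)\big)\frac{(n-1)!}{2n^n}\,e^{2h(G)}\prod_{i=2}^n\sqrt{\frac{1-\xi_i}{1+\xi_i}}.
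\]
For $G=K_n$, the error factor is $1+\frac1{2n}+O(n^{-2})$, so the order of our error term cannot be improved.

For the example in Theorem~\ref{thm:cor}(ii) with $k=q=3$, the chain of $\theta=0$ is balanced by symmetry, and $\rho(0)=(1+\sqrt3)/3+O(1/n)$. Hence $\Psi(G)=\Theta\big((\frac{1+\sqrt3}3)^n(n-1)!\big)$, whereas \eqref{eq:JX} gives only $(8/9-o(1))^nn!$.

We have not treated the boundary case $\delta=1/2$. Theorem~\ref{thm:tight} is false there, since $\log\Psi(K_{n/2,n/2})=n\eta(K_{n/2,n/2})-n+O(1)$. It remains open whether the weaker estimate $\log\Psi(G)=n\eta(G)-n+o(n)$ holds for $k\ge3$ all the way down to the exact codegree threshold for tight Hamilton cycles.

\begin{thebibliography}{99}

\bibitem{CK1} B.~Cuckler and J.~Kahn, \emph{Entropy bounds for perfect matchings and Hamiltonian cycles}, Combinatorica \textbf{29} (2009), 327--335.

\bibitem{CK2} B.~Cuckler and J.~Kahn, \emph{Hamiltonian cycles in Dirac graphs}, Combinatorica \textbf{29} (2009), 299--326.

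\bibitem{Dirac} G.~A.~Dirac, \emph{Some theorems on abstract graphs}, Proc. London Math. Soc. (3) \textbf{2} (1952), 69--81.

\bibitem{DW} A.~Divoux and S.~Wang, \emph{The maximum number of Hamiltonian cycles in tournaments}, arXiv:2610.23755.

\bibitem{FHM} A.~Ferber, L.~Hardiman and A.~Mond, \emph{Counting Hamilton cycles in Dirac hypergraphs}, Combinatorica \textbf{43} (2023).

\bibitem{GGJKO} S.~Glock, S.~Gould, F.~Joos, D.~K\"uhn and D.~Osthus, \emph{Counting Hamilton cycles in Dirac hypergraphs}, Combin. Probab. Comput. \textbf{30} (2021), 631--653.

\bibitem{JX} F.~Joos and X.~Xie, \emph{Counting tight Hamilton cycles in Dirac hypergraphs}, arXiv:2604.14978.

\bibitem{KMP} T.~Kelly, A.~M\"uyesser and A.~Pokrovskiy, \emph{Optimal spread for spanning subgraphs of Dirac hypergraphs}, arXiv:2308.08535.

\bibitem{KMO} D.~K\"uhn, R.~Mycroft and D.~Osthus, \emph{Hamilton $\ell$-cycles in uniform hypergraphs}, J. Combin. Theory Ser. A \textbf{117} (2010), 910--927.

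\bibitem{KSW} M.~Kwan, R.~Safavi and Y.~Wang, \emph{Counting perfect matchings in Dirac hypergraphs}, arXiv:2408.09589.

\bibitem{Luria} Z.~Luria, \emph{New bounds on the number of $n$-queens configurations}, arXiv:1705.05225.

\bibitem{McC} P.~McCullagh, \emph{An asymptotic approximation for the permanent of a doubly stochastic matrix}, arXiv:1205.5723.

\bibitem{MPS} R.~Montgomery and M.~Pavez-Sign\'e, \emph{Counting spanning subgraphs in dense hypergraphs}, Combin. Probab. Comput. \textbf{33} (2024).

\bibitem{Rad} J.~Radhakrishnan, \emph{An entropy proof of Bregman's theorem}, J. Combin. Theory Ser. A \textbf{77} (1997), 161--164.

\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski and E.~Szemer\'edi, \emph{An approximate Dirac-type theorem for $k$-uniform hypergraphs}, Combinatorica \textbf{28} (2008), 229--260.

\bibitem{Yi} Z.~Yi, \emph{Diffuse Gaussian truncation for deterministic approximate counting}, arXiv:2609.04079.

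\end{thebibliography}

\end{document}
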